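\documentclass[oneside,11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[ruled,lined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{TheoremLetter}{Theorem}
\renewcommand{\theTheoremLetter}{\Alph{TheoremLetter}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The $A_2$ exponent of the strong maximal function in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the norm of the strong maximal operator on $L^2(\mathbb{R}^d,w)$ is at most $[w]_{A_2}$ times a power of its logarithm. The optimal exponent is therefore $1$ in every dimension, while the exponents in the literature grow linearly with $d$. The same estimate holds for the product square function, and for $1<p<2$ the maximal operator has the optimal exponent $1/(p-1)$.

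The main tool is a structure theorem for sparse collections of dyadic rectangles. It attaches a local height function to each rectangle, in such a way that the portions of the rectangles where these heights are small have controlled overlap.
\end{abstract}
\maketitle

\section{Introduction}

Let $w$ be a weight on $\mathbb{R}^d$ and write $\av{f}_R$ for the Lebesgue average of $f$ over $R$. The strong maximal operator and the strong $A_p$ characteristic are
\[
 Mf=\sup_R\av{|f|}_R\one_R,\qquad
 [w]_{A_p}=\sup_R\av{w}_R\av{w^{-1/(p-1)}}_R^{p-1},
\]
where $R$ runs over all axis-parallel rectangles. For $1<p<\infty$ the operator $M$ is bounded on $L^p(w)$ exactly when $[w]_{A_p}$ is finite. We are interested in how fast its norm can grow with the characteristic.

When $d=1$ the answer is Buckley's theorem \cite{Buckley}: the norm is $O([w]_{A_p}^{1/(p-1)})$, and this exponent is optimal. Applying it in each variable gives the exponent $d/(p-1)$, and the problem is to locate the correct exponent between these two. The usual route to sharp weighted bounds is closed, because $M$ does not admit sparse domination by $L^1$ averages \cite{BCOR}.

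There has been recent progress from both sides. A.~Lerner \cite{Lerner} constructed planar weights of arbitrarily large characteristic for which
\begin{equation}\label{lerner}
 \|M\|_{L^2(w)}\gtrsim [w]_{A_2}\sqrt{\log [w]_{A_2}}.
\end{equation}
S.~Ombrosi and G.~Rey \cite{OR} lowered the exponent given by iteration in the plane, and then in higher dimensions by grouping the variables in pairs. Any bound obtained by grouping variables in this way has an exponent which grows linearly with $d$.

Our main result is that the exponent does not grow at all.

\begin{TheoremLetter}\label{thmA}
Let $d\ge1$ and $1<p\le 2$. There is a constant $C=C(d,p)$ such that every strong $A_p$ weight on $\mathbb{R}^d$ satisfies
\[
 \|M\|_{L^p(w)}\le C\,[w]_{A_p}^{\frac1{p-1}}\log^C(e[w]_{A_p}).
\]
\end{TheoremLetter}

Weights depending on one variable show that the exponent cannot be lowered, and by \eqref{lerner} the logarithm cannot be omitted. We do not find the best power of the logarithm. Nor do we determine the exponent for $p>2$, where we only show that it is at most $1$ in every dimension (Remark \ref{rem:largep}).

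On the way we prove the corresponding result for the product Haar functions $H_R$, normalized in $L^2$. Here too the exponent is optimal already when $d=1$, see \cite{HTV}.

\begin{TheoremLetter}\label{thmB}
There is a constant $C=C(d)$ such that
\[
 \Bigl(\sum_{R\text{ dyadic}}|\av{f,H_R}|^2\av{w}_R\Bigr)^{1/2}
 \le C\,[w]_{A_2}\log^C(e[w]_{A_2})\,\|f\|_{L^2(w)}.
\]
\end{TheoremLetter}

Both theorems reduce to a finite model. Fix a large integer $N$. From now on an \emph{interval} is a dyadic subinterval of $[0,1)$ of length at least $2^{-N}$, a \emph{leaf} is an interval of length $2^{-N}$, and a \emph{rectangle} is a product of intervals. All functions are real and constant on products of leaves, which we identify with points.

\begin{definition}
A sequence $a=(a_R)$ indexed by rectangles is \emph{sparse} if there are functions $\varphi_R\ge0$, supported in $R$, with $\av{\varphi_R}_R=a_R$ and $\sum_R\varphi_R\le1$. Its \emph{height} at a rectangle $P$, and in particular at a point, is
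\[
 h_a(P)=\sum_{R\supseteq P}a_R.
\]
\end{definition}

Our starting point is an idea from Rey's greedy algorithm for sparse collections \cite{Rey}. That algorithm orders a collection so that each set has a large portion on which the height of the later sets is small. These portions then have small overlap, because the first one to contain a given point sees all the others.

For intervals one can simply order by inclusion. The height seen by $I$ then comes from a sparse sequence inside $I$, so its average with respect to an $A_2$ weight is $O([w]_{A_2})$. Rectangles through a point need not be nested, and a rectangle that looks only at its own subrectangles misses all those which cross it. We show that it can be made to see them, if its subrectangles are given a different sparse sequence.

\begin{TheoremLetter}\label{thmC}
Let $a$ be a sparse sequence. For every rectangle $R$ there is a sparse sequence $b^R$, supported on the subrectangles of $R$, such that
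\[
 \sum\bigl\{a_R:\ R\supseteq P,\ h_{b^R}(P)\le t\bigr\}\lesssim t\log^Ct
\]
for every rectangle $P$ and every $t\ge2$. The constants depend only on $d$.
\end{TheoremLetter}

Theorem \ref{thmC} is proved in section \ref{sec:structure}, and in section \ref{sec:embedding} we turn it into a weighted Carleson embedding.

In section \ref{sec:square} we deduce Theorem \ref{thmB} by moving the Haar differences from $f$ to a small power of the weight.

Section \ref{sec:maximal} contains the proof of Theorem \ref{thmA}. A greedy selection covers a fixed proportion of each level set of $Mf$ by rectangles whose overlap is polynomial in $[w]_{A_2}$. On such a collection, averages can be compared with square functions at a logarithmic cost.

\section{A structure theorem for sparse sequences}\label{sec:structure}

The letters $c,C$ and all implicit constants depend only on $d$, and on $p$ when it is present. We write $[d]=\{1,\dots,d\}$, and $R=R_J\times R_{J^c}$ for $J\subseteq[d]$. The set $J$ is \emph{proper} if $\emptyset\ne J\ne[d]$.

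Let $\delta_R$ be the sequence equal to $1$ at $R$ and to $0$ elsewhere, and let $a|_R$ be the restriction of $a$ to the subrectangles of $R$. It is immediate from the definition that $\delta_R$ is sparse. Sparseness is also preserved by restrictions, by tensor products, and by combinations with non-negative coefficients of sum at most $1$.

We argue by induction on $d$. Suppose Theorem \ref{thmC} holds in all lower dimensions with right-hand side $\Psi(t)\lesssim t\log^Ct$. The rectangles that cross a given one leave on it a slice of the sequence $a$, and slices of sparse sequences need not be sparse. The following lemma measures the failure by a height in the complementary variables.

\begin{lemma}\label{lem:slice}
Let $a$ be sparse and $J$ proper. For each $R$ there is a sparse sequence $c_J^R\ge\frac12\delta_{R_{J^c}}$ in the variables $J^c$, supported on the subrectangles of $R_{J^c}$, with the following property. For every rectangle $L_0$ in the variables $J^c$ and every $s\ge1$, the formula
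\[
 (e_J^{L_0,s})_I=\frac1{2\Psi(4s)}\sum\bigl\{a_{I\times L}:\ L\supseteq L_0,\ h_{c_J^{I\times L}}(L_0)\le s\bigr\}
\]
defines a sparse sequence in the variables $J$.
\end{lemma}

\begin{proof}
For $R=I\times L$ and a point $z$ in the variables $J$ put $\psi_R(z)=\av{\varphi_R(z,\cdot)}_L$. This function is supported in $I$ and $\av{\psi_R}_I=a_R$. For fixed $z$ the sequence $L\mapsto\sum_I\psi_{I\times L}(z)$ is sparse, as the functions $\sum_I\varphi_{I\times L}(z,\cdot)$ show. Let $b^{L,z}$ be the sequences that the induction hypothesis associates with it, and define
\[
 c_J^R=\frac12\delta_L+\frac1{2a_R|I|}\int_I\psi_R(z)\,b^{L,z}\,dz,
\]
omitting the second term if $a_R=0$. This sequence is sparse.

Now consider the functions
\[
 \varphi'_I(z)=\sum\bigl\{\psi_{I\times L}(z):\ L\supseteq L_0,\ h_{b^{L,z}}(L_0)\le4s\bigr\}.
\]
They satisfy $\sum_I\varphi_I'\le\Psi(4s)$ by the choice of $b^{L,z}$. If $h_{c_J^R}(L_0)\le s$, then the mean of $h_{b^{L,z}}(L_0)$ with respect to $\psi_R(z)\,dz$ is at most $2s$. By Markov's inequality, the term with index $L$ then contributes at least $a_R/2$ to $\av{\varphi'_I}_I$. Hence $\av{\varphi_I'}_I/\Psi(4s)\ge(e_J^{L_0,s})_I$, which proves the lemma.
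\end{proof}

The slice has been divided by roughly $s$, while the other variables carry a sparse sequence of height roughly $s$. In their tensor product the two factors cancel. This cancellation is the reason why the power of $t$ in Theorem \ref{thmC} is independent of $d$. Sorting pairs of rectangles by the directions in which one of them is thinner, as we do below, is a familiar device; see \cite{CF} and \cite{MPVZ}.

\begin{proof}[Proof of Theorem \ref{thmC}]
Define
\begin{equation}\label{def:b}
 b^R=2^{-d-1}\biggl[a|_R+\sum_{J\text{ proper}}\Bigl(\delta_{R_J}+\sum_{k\ge0}\frac{e_J^{R_{J^c},2^k}|_{R_J}}{2(k+1)^2}\Bigr)\otimes c_J^R\biggr].
\end{equation}
The coefficients add up to at most $1$, so $b^R$ is sparse. When $d=1$ there are no proper sets, and the argument below needs no induction hypothesis.

Fix $P$ and $t$, and let $\mathcal F=\{R\supseteq P: h_{b^R}(P)\le t\}$. For $R\in\mathcal F$ the term $\delta_{R_J}\otimes c_J^R$ in \eqref{def:b} shows that
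\[
 \tfrac12\le h_{c_J^R}(P_{J^c})\le2^{d+1}t.
\]
We can therefore split $\mathcal F$ into $O(\log^Ct)$ classes, in each of which there are fixed integers $k_J\ge0$ with $2^{k_J}\lesssim t$ and
\[
 2^{k_J-1}\le h_{c_J^R}(P_{J^c})\le2^{k_J}\qquad\text{for all proper }J.
\]
It suffices to bound $n=\sum_{R\in\mathcal G}a_R$ for one such class $\mathcal G$.

For $R\in\mathcal G$ and $J\ne\emptyset$ let
\[
 n_J(R)=\sum\bigl\{a_{R'}:\ R'\in\mathcal G,\ R'_J\subseteq R_J,\ R'_{J^c}\supseteq R_{J^c}\bigr\}.
\]
First, $n_{[d]}(R)\le h_{a|_R}(P)\lesssim t$. Next let $J$ be proper, $k=k_J$, and $e=e_J^{R_{J^c},2^k}|_{R_J}$. Every $R'$ counted in $n_J(R)$ satisfies
\[
 h_{c_J^{R'}}(R_{J^c})\le h_{c_J^{R'}}(P_{J^c})\le2^k,
\]
so $n_J(R)\le2\Psi(2^{k+2})h_e(P_J)$. On the other hand, \eqref{def:b} gives
\[
 t\ge h_{b^R}(P)\gtrsim(k+1)^{-2}\,2^k\,h_e(P_J).
\]
Thus $n_J(R)\lesssim t\log^Ct$.

Any two rectangles of $\mathcal G$ contain $P$, so their sides are nested in each direction. Consequently one of the two is counted in some $n_J$ of the other, and
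\[
 n^2\le2\sum_{R\in\mathcal G}a_R\sum_{J\neq\emptyset}n_J(R)\lesssim n\,t\log^Ct.\qedhere
\]
\end{proof}

\section{An embedding for $A_2$ weights}\label{sec:embedding}

Let us justify the use of the finite model. By the one-third trick, the strong maximal operator is dominated by $3^d$ maximal operators over products of dyadic grids. A finite set of rectangles from one such product lies in finitely many disjoint cubes of the grid, and we rescale each cube to $[0,1)^d$. Replace $w$ and a bounded function $f$ by their averages on cubes of side $2^{-N}$. By Jensen's inequality this does not increase the dyadic characteristic. An estimate which is uniform in $N$ then passes to the limit by dominated convergence. The same applies to the square function.

So $M$ and $[w]_{A_p}$ will now refer to the finite model. Until the last step of section \ref{sec:maximal} we fix a weight $w$ and write
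\[
 \sigma=w^{-1},\qquad Q=10[w]_{A_2},\qquad \|f\|_w=\|f\|_{L^2(w)}.
\]
We denote by $\av{g}^\sigma_R$ the average with respect to $\sigma$, and by $M_\sigma$ the associated maximal operator. For $E\subseteq R$ we have $|E|^2\le w(E)\sigma(R)$, and hence
\begin{equation}\label{doubling}
 w(R)\le Q\,(|R|/|E|)^2\,w(E).
\end{equation}

If $I$ has halves $I_\pm$ put $\Delta_Ig=\frac12(\av g_{I_+}-\av g_{I_-})$, and if $I$ is a leaf put $\Delta_Ig=\av g_I$. The number $\Delta_R^Jf$ is obtained by applying $\Delta_{R_i}$ in the variables $i\in J$ and averaging over $R_i$ in the others. Define
\[
 S_Jf(x)^2=\sum_{I\ni x_J}\ \sup_{L\ni x_{J^c}}(\Delta^J_{I\times L}f)^2.
\]
We omit $J$ from the notation when $J=[d]$. Thus $\|Sf\|_w^2=\sum_R(\Delta_Rf)^2w(R)$, which dominates the sum in Theorem \ref{thmB}.

The following estimates are standard, apart from our need to track the constants. Parts (a), (b) and (d) will be used only where a power of $Q$ is harmless. Part (d) is a quantitative form of a theorem of R.~Fefferman \cite{Fefferman}.

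\begin{lemma}\label{lem:rough}\leavevmode
\begin{enumerate}
\item[(a)] For every weight $v$ we have $\|M\|_{L^p(v)}\lesssim[v]_{A_p}^{d/(p-1)}$ and $\|S_J\|_{L^2(v)}\lesssim[v]_{A_2}^d$.
\item[(b)] If $0\le\beta\le1$ then $\int_R\beta w\lesssim\av\beta_R^{c/Q}w(R)$.
\item[(c)] If $a$ is sparse then $\sum_{R\subseteq U}a_R\sigma(R)\lesssim Q\sigma(U)$ for every set $U$.
\item[(d)] $\|M_\sigma\|_{L^{4/3}(\sigma)}\le Q^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Jensen's inequality, averaging a weight over intervals in some of the variables does not increase its characteristic in the others. So we can apply, one variable at a time, Buckley's theorem and the linear $A_2$ bound for the one-parameter dyadic square function \cite{HTV}. For $S_J$ we treat the variables in $J^c$ first. In one variable the leaves contribute exactly $\int f^2v$.

(b) Consider the one-parameter grid obtained from $R$ by repeatedly halving all the sides which are not leaves. Let $F_j$ be the union of its maximal elements on which the average of $w$ exceeds $2^{(d+1)j}\av w_R$. The set $F_{j+1}$ occupies at most half of each of them, so $w(F_{j+1})\le(1-\frac1{4Q})w(F_j)$ by \eqref{doubling}. Hence
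\[
 \int_R\beta w\le\bigl(2^{(d+1)j}\av\beta_R+e^{-j/(4Q)}\bigr)w(R).
\]
Take the largest $j$ with $2^{(d+1)j}\le\av\beta_R^{-1/2}$.

(c) We have $\av\sigma_R\le Q\av w_R^{-1}\le Q\av{\sigma^{1/2}}_R^2$. So the sum is at most
\[
 Q\sum_R\int\varphi_R\,M(\sigma^{1/2}\one_U)^2\lesssim Q\sigma(U).
\]

(d) For $g\ge0$, the inequality $\av\sigma_R^{-2/3}\le\av{w^{2/3}}_R$ gives $(M_\sigma g)^{2/3}\le M\bigl((wM(g\sigma))^{2/3}\bigr)$. Applying (a) to $\sigma\in A_2$, and then to $w^{1/3}$, whose $A_{4/3}$ characteristic is at most $Q^{1/3}$, we obtain
\[
 \int(M_\sigma g)^{4/3}\sigma\le Q^C\int M(g\sigma)^{4/3}w^{1/3}\le Q^{C}\int g^{4/3}\sigma.\qedhere
\]
\end{proof}

Part (c) is a Carleson condition with the right constant. The usual passage from it to an embedding goes through $M_\sigma$ and loses a power of $Q$. Theorem \ref{thmC} avoids this loss. In one parameter, a similar division by a local height underlies the entropy bounds of Treil and Volberg \cite{TV}.

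\begin{theorem}\label{thm:embedding}
If $a$ is sparse then
\[
 \sum_Ra_R\,\sigma(R)\,(\av g_R^\sigma)^2\lesssim Q\log^CQ\int g^2\sigma.
\]
\end{theorem}

\begin{proof}
Assume $g\ge0$. On $R$ define $\rho_R=2+h_{b^R}$, so that $\int_R\rho_R\sigma\lesssim Q\sigma(R)$ by Lemma \ref{lem:rough}(c). Let $F(R)=\{x\in R:\rho_R(x)\le A\}$, where $A$ is a large power of $Q$. We use Cauchy--Schwarz, and then Theorem \ref{thmC} on each dyadic range of values of $\rho_R(x)$:
\[
 \sum_R\frac{a_R}{\sigma(R)}\Bigl(\int_{F(R)}g\sigma\Bigr)^2
 \lesssim Q\int g^2\sigma\sum_R\frac{a_R\one_{F(R)}}{\rho_R}
 \lesssim Q\log^CA\int g^2\sigma.
\]
For the remaining part, $\sigma(R\setminus F(R))\lesssim(Q/A)\sigma(R)$, so H\"older's inequality gives
\[
 (\av{g\one_{R\setminus F(R)}}_R^\sigma)^2\lesssim(Q/A)^{2/3}(\av{g^{3/2}}_R^\sigma)^{4/3}.
\]
Applying Lemma \ref{lem:rough}(c) to the level sets of $M_\sigma(g^{3/2})$, and then (d), we find
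\[
 \sum_Ra_R\sigma(R)(\av{g^{3/2}}_R^\sigma)^{4/3}\lesssim Q\int M_\sigma(g^{3/2})^{4/3}\sigma\le Q^C\int g^2\sigma.
\]
The factor $(Q/A)^{2/3}$ absorbs $Q^C$ once $A$ is a sufficiently large power of $Q$.
\end{proof}

\section{Bounding the square function}\label{sec:square}

To use Theorem \ref{thm:embedding} we must replace the differences of $f$ by averages. The next lemma transfers the differences to an auxiliary function $u$. It is a weighted dyadic relative of Merryfield's lemma \cite{Merryfield}, and it depends on the strict convexity gained by taking the exponent of $\sigma$ slightly below $1$.

\begin{lemma}\label{lem:transfer}
For $0<\varepsilon\le\frac12$ and all functions $u$ and $f$,
\[
 \sum_R|R|\frac{\av u_R^2(\Delta_Rf)^2}{\av\sigma_R^{1-\varepsilon}}
 \lesssim\varepsilon^{-2d}\sum_R|R|\frac{(\Delta_Ru)^2\av f_R^2}{\av\sigma_R^{1-\varepsilon}}.
\]
The constant does not depend on the positive function $\sigma$.
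\end{lemma}

\begin{proof}
It is enough to treat $d=1$. Indeed, we can then apply that case in each variable in turn, keeping the other sides of $R$ fixed.

Put $\gamma=1-\varepsilon$. We claim that for $m,n\in\mathbb R$ and $|s|<1$
\begin{equation}\label{twopoint}
 Y:=\frac12\sum_\pm\frac{(m\pm n)^2}{(1\pm s)^\gamma}\ge m^2+\frac\varepsilon8n^2.
\end{equation}
Write $(1\pm s)^\gamma=v(1\pm\theta)$. Then $|\theta|\le|s|$, and the binomial series gives $v\le1-\varepsilon s^2/4$. Therefore
\[
 Y=\frac1v\Bigl(m^2+\frac{(n-m\theta)^2}{1-\theta^2}\Bigr)
 \ge m^2+\frac\varepsilon4\bigl(m^2\theta^2+(n-m\theta)^2\bigr)\ge m^2+\frac\varepsilon8n^2.
\]

Let $\mathcal B(I)=\av u_I^2\av f_I^2\av\sigma_I^{-\gamma}$. Suppose $I$ is not a leaf, and put $x=\av u_I\Delta_If$ and $y=\av f_I\Delta_Iu$. The product $\av u\av f$ takes the values $m\pm n$ on the two halves of $I$, where
\[
 m=\av u_I\av f_I+\Delta_Iu\,\Delta_If,\qquad n=x+y.
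\]
We have $m^2\ge\av u_I^2\av f_I^2-\frac\varepsilon{32}x^2-\frac{32}\varepsilon y^2$ and $n^2\ge\frac12x^2-y^2$. So \eqref{twopoint} yields
\[
 \frac{\mathcal B(I_+)+\mathcal B(I_-)}2-\mathcal B(I)\ge\av\sigma_I^{-\gamma}\Bigl(\frac\varepsilon{32}x^2-\frac{33}\varepsilon y^2\Bigr).
\]
Multiply by $|I|$ and sum. The left side telescopes to at most $\sum_{I\text{ leaf}}|I|\mathcal B(I)$, which is the contribution of the leaves to either side of the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We show that
\begin{equation}\label{square}
 \|Sf\|_w\lesssim Q\log^CQ\,\|f\|_w.
\end{equation}
Take $\varepsilon=1/\log Q$, $u=w^{\varepsilon/2}$ and $v=\sigma^\varepsilon=u^{-2}$. Since $Q^\varepsilon=e$, Jensen's inequality gives
\[
 \av u_R^2\ge\av\sigma_R^{-\varepsilon},\qquad
 \av\sigma_R^\varepsilon\le e\av w_R^{-\varepsilon}\le e\av v_R,\qquad [v]_{A_2}\le e.
\]
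Set $a_R=(\Delta_Ru)^2\av\sigma_R^\varepsilon$. For any union of rectangles $U$, Lemma \ref{lem:rough}(a) applied to $v$ shows that
\[
 \sum_{R\subseteq U}a_R|R|\le e\|S(u\one_U)\|_v^2\lesssim\int_Uu^2v=|U|.
\]
H\"anninen's theorem \cite{Hanninen} states that if $\sum_{R\subseteq U}a_R|R|\le C|U|$ for all such $U$, then there are disjoint measurable sets $E_R\subseteq R$ with $C|E_R|\ge a_R|R|$. Averaging their indicators over products of leaves, we see that $a/C$ is sparse. Now Lemma \ref{lem:transfer} gives
\[
 \|Sf\|_w^2\le Q\sum_R|R|\frac{\av u_R^2(\Delta_Rf)^2}{\av\sigma_R^{1-\varepsilon}}
 \lesssim Q\log^{2d}Q\sum_Ra_R\,\sigma(R)\,(\av{fw}_R^\sigma)^2,
\]
and Theorem \ref{thm:embedding} with $g=fw$ finishes the proof.
\end{proof}

\section{Passing to the maximal function}\label{sec:maximal}

We will use that a large average on $R$ forces large differences at almost all points of $R$. This comes from the exponential square estimate of Chang, Wilson and Wolff \cite{CWW}, which Pipher \cite{Pipher} carried over to two parameters. We state it as a partition of unity, since that form can be iterated in any number of variables.

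\begin{lemma}\label{lem:onevariable}
Let $T\ge4$ and let $g_0,\dots,g_m$ have non-zero averages on an interval $I_0$. Call $I\subseteq I_0$ \emph{good} if $|\av{g_j}_{I'}-\av{g_j}_{I_0}|\le\frac12|\av{g_j}_{I_0}|$ for all $j$ and all $I\subseteq I'\subseteq I_0$. Let $\mathcal N$ consist of the maximal subintervals of $I_0$ that are not good. Then
\[
 \one_{I_0}=\sum_{I\text{ good}}\sum_j\alpha_{I,j}\one_I+\sum_{I\in\mathcal N}\beta_I\one_I
\]
with non-negative coefficients satisfying
\[
 \alpha_{I,j}\le T\frac{(\Delta_Ig_j)^2}{\av{g_j}_{I_0}^2},\qquad
 \sum_{I\in\mathcal N}\beta_I|I|\le2(m+1)e^{-T/8}|I_0|.
\]
\end{lemma}

\begin{proof}
Normalize $\av{g_j}_{I_0}=1$. Going down from $I_0$, take each $\alpha_{I,j}$ as large as its bound allows, subject to the running total being at most $1$. At a good leaf the bound is at least $T/4$, so the total reaches $1$. For $I\in\mathcal N$ let $\beta_I$ be what is missing from the total.

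If $\beta_I>0$, then $\sum_{I\subsetneq I'\subseteq I_0}(\Delta_{I'}g_j)^2<1/T$ for every $j$, while $|\av{g_j}_I-1|>\frac12$ for some $j$. So one of the $2(m+1)$ quantities
\[
 \exp\Bigl(\pm\frac T2(\av{g_j}_I-1)-\frac{T^2}8\sum_{I\subsetneq I'\subseteq I_0}(\Delta_{I'}g_j)^2\Bigr)
\]
exceeds $e^{T/8}$. Each is a supermartingale starting at $1$, because $\cosh x\le e^{x^2/2}$. The last estimate follows.
\end{proof}

We iterate this in two ways. The first keeps the average of $f$ under control but produces products of differences, namely
\[
 \Pi_\lambda(P)=\sum_\pi\prod_{J\in\pi}\Bigl(\frac{\Delta_P^Jf}\lambda\Bigr)^2,
\]
where $\pi$ runs over the partitions of $[d]$. The second produces only $Sf$.

\begin{lemma}\label{lem:descent}
Let $f\ge0$, $\lambda=\av f_R>0$ and $T\ge4$.
\begin{enumerate}
\item[(i)] There is a function $0\le\beta\le1$ with $\av\beta_R\lesssim e^{-T/8}$ such that on $R$
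\[
 1-\beta\lesssim T^d\sum\bigl\{\Pi_\lambda(P)\one_P:\ P\subseteq R,\ 2^{-d}\lambda\le\av f_P\le2^d\lambda\bigr\}.
\]
\item[(ii)] Suppose $f$ vanishes on every $P\subseteq R$ with $\av w_P>B\av w_R$. Then there is a function $0\le\beta\le1$ with $\int_R\beta w\lesssim Be^{-T/8}w(R)$ such that $1-\beta\le T^d\lambda^{-2}(Sf)^2$ on $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases we decompose $\one_R$ one variable at a time. After $i$ steps it is the sum of a non-negative remainder and of main terms $\alpha\one_P$, where $\alpha>0$ and $P\subseteq R$ differs from $R$ only in its first $i$ sides. We then apply Lemma \ref{lem:onevariable} on the side $P_{i+1}$ of each main term, and add the terms coming from $\mathcal N$ to the remainder. Each step adds $O(e^{-T/8}|R|)$ to the integral of the remainder. The function $\beta$ is the final remainder.

For (ii), use the single function of $x_{i+1}$ whose average on $I\subseteq P_{i+1}$ is $\Delta_{P'}^{[i]}f$. Here $P'$ is $P$ with the side $P_{i+1}$ replaced by $I$. By induction, each $P$ occurs at most once after $i$ steps, and its coefficient satisfies
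\[
 \alpha\le T^i\lambda^{-2}(\Delta_P^{[i]}f)^2.
\]
In particular the average needed in the next step is non-zero. If $P'$ enters the remainder, then the parent of $I$ is good, so $f$ does not vanish identically on the corresponding parent of $P'$. The hypothesis gives $\av w_{P'}\le2B\av w_R$, and the estimate for $\int_R\beta w$ follows.

For (i), the main terms are indexed by pairs $(P,\pi)$, with $\pi$ a partition of $[i]$, and satisfy
\begin{equation}\label{invariant}
 \alpha\lesssim T^i\prod_{J\in\pi}(\Delta_P^Jf/\lambda)^2,\qquad 2^{-i}\lambda\le\av f_P\le2^i\lambda.
\end{equation}
Use the functions whose averages on $I$ are $\av f_{P'}$ and $\Delta^J_{P'}f$ for $J\in\pi$. A term produced by the first function gets the partition $\pi\cup\{\{i+1\}\}$. A term produced by the function with index $J$ gets the partition in which $i+1$ is added to $J$. Since $I$ is good, all these averages change by a factor between $\frac12$ and $2$ from $P$ to $P'$, so \eqref{invariant} persists. Each pair determines the earlier ones, and hence occurs at most once.
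\end{proof}

We would like to apply (ii) with $T\sim\log Q$. Its exceptional set is then only polynomially small in $R$, so we first need rectangles which have polynomially large disjoint portions. Part (i) will provide them.

Fix $f\ge0$ with $\|f\|_w=1$, and let $\Omega_k$ be the union of the rectangles with $2^k<\av f_R\le2^{k+1}$. Then
\begin{equation}\label{levels}
 \sum_k4^kw(\Omega_k)\sim\|Mf\|_w^2\le Q^C.
\end{equation}

\begin{lemma}\label{lem:cover}
There are sets $Z_k$ and $W_k$ with
\[
 w(\Omega_k)\le2^{d+1}\bigl(w(Z_k)+w(W_k)\bigr),\qquad\sum_k4^kw(W_k)\le1,
\]
and coefficients $a^k_P\ge0$, supported on rectangles with $\av f_P\sim2^k$, such that
\[
 \sum_Pa_P^k\one_P\ge\one_{Z_k},\qquad\sum_Pa_P^k\,w(P)\le Q^Cw(\Omega_k).
\]
\end{lemma}

\begin{proof}
We start with a selection whose overlap is exponential in $Q$, following the proof of the weighted Solyanik estimates in \cite{HP}. By Lemma \ref{lem:rough}(b) there is $\delta=e^{-CQ}$ such that a subset of density less than $\delta$ in a rectangle carries at most half of its $w$-measure. Go through the rectangles defining $\Omega_k$ in any order, and keep $R$ if at least $\delta^d|R|$ of it lies outside those already kept. Let $U$ be the union of the kept rectangles. By \eqref{doubling},
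\begin{equation}\label{expoverlap}
 \sum_{R\text{ kept}}w(R)\le Q\delta^{-2d}w(U).
\end{equation}

We claim that $w(\Omega_k)\le2^dw(U)$. An \emph{$i$-segment} is a rectangle whose sides other than the $i$-th are leaves. Let $U_0=U$, and let $U_i$ be the union of the $i$-segments in which the complement of $U_{i-1}$ has density less than $\delta$. The maximal such segments are disjoint, so $w(U_i)\le2w(U_{i-1})$. Given a rectangle $R$ defining $\Omega_k$, let $D_0=R\setminus U$, and let $D_i$ be the union of the maximal $i$-segments of $R$ in which $D_{i-1}$ has density at least $\delta$. By induction $R\setminus U_i\subseteq D_i$, $|D_i|<\delta^{d-i}|R|$, and on $R$ the function $\one_{D_i}$ does not depend on $x_1,\dots,x_i$. So $D_d$ is empty and $\Omega_k\subseteq U_d$, which proves the claim.

Apply Lemma \ref{lem:descent}(i) to each kept rectangle, obtaining functions $\beta_R$. If $T$ is a large multiple of $Q^2$, then Lemma \ref{lem:rough}(b) and \eqref{expoverlap} give $\sum_R\int_R\beta_Rw\le\frac14w(U)$. Hence $U'=\{x\in U:\sum_R\beta_R\one_R\le\frac12\}$ has $w(U')\ge\frac12w(U)$. Put
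\[
 a_P^k=CT^d\,\Pi_{2^k}(P)\quad\text{if $P\subseteq\Omega_k$ and $2^{k-d}\le\av f_P\le2^{k+d+1}$,}
\]
and $a_P^k=0$ otherwise. Then $\sum_Pa_P^k\one_P\ge1$ on $U'$.

It remains to discard the places where this sum is too large. Let
\[
 V_k=\Bigl\{\max_{J\neq\emptyset}S_Jf>A2^k\Bigr\},\qquad W_k=\{M\one_{V_k}>\tfrac12\},\qquad Z_k=U'\setminus W_k.
\]
By Lemma \ref{lem:rough}(a) we have $\sum_k4^kw(W_k)\le Q^CA^{-2}$, which is at most $1$ when $A$ is a suitable power of $Q$. Reset $a_P^k$ to $0$ whenever $P\subseteq W_k$; this changes nothing on $Z_k$. The remaining rectangles satisfy $w(P)\le4Qw(P\setminus V_k)$ by \eqref{doubling}. For every partition $\pi$,
\[
 \sum_{P\ni x}\prod_{J\in\pi}(\Delta_P^Jf)^2\le\prod_{J\in\pi}S_Jf(x)^2,
\]
so $\sum_Pa_P^k\one_P\lesssim T^dA^{2d}\le Q^C$ outside $V_k$. Integrating against $w$ over $\Omega_k\setminus V_k$ gives the last estimate.
\end{proof}

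As in \cite{Rey}, a bound on an average lets us pick one good set at a time.

\medskip
\begin{algorithm}[H]
\DontPrintSemicolon
\caption{Selection at level $k$}\label{algo}
Set $Z=Z_k$ and $\mathcal S_k=\emptyset$.\;
\While{$w(Z)>2^{-d-2}w(\Omega_k)$}{
 Among the $R$ with $a_R^k>0$, choose one maximizing $w(R\cap Z)/w(R)$.\;
 Add $R$ to $\mathcal S_k$, set $E(R)=R\cap Z$, and replace $Z$ by $Z\setminus R$.\;
}
\KwResult{The collection $\mathcal S_k$ and the disjoint sets $E(R)$.}
\end{algorithm}
\medskip

While the loop runs, Lemma \ref{lem:cover} gives $\sum_Pa_P^kw(P\cap Z)\ge w(Z)\ge Q^{-C}\sum_Pa_P^kw(P)$. So every selected rectangle satisfies
\begin{equation}\label{portion}
 w(E(R))\ge Q^{-C}w(R),
\end{equation}
and the algorithm terminates. At that moment $w(\Omega_k)\lesssim w(W_k)+\sum_{R\in\mathcal S_k}w(E(R))$. Let $\mathcal S$ be the union of the $\mathcal S_k$, with repetitions. Using \eqref{levels} we obtain
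\begin{equation}\label{selected}
 \|Mf\|_w^2\lesssim1+\sum_k4^k\sum_{R\in\mathcal S_k}w(E(R)),\qquad
 \sum_{R\in\mathcal S}\av f_R^2\,w(R)\le Q^C.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmA} for $p=2$]
We cut $f$ into pieces to which Lemma \ref{lem:descent}(ii) applies. Write $f=g\sigma$ and
\[
 \mathcal T_j=\{R\in\mathcal S:2^j\le\av g_R^\sigma<2^{j+1}\}.
\]
Since $(\av g_R^\sigma)^2\sigma(R)\le\av f_R^2w(R)$, it follows from \eqref{selected} that
\begin{equation}\label{Tj}
 \sum_j4^j\sum_{R\in\mathcal T_j}\sigma(R)\le Q^C.
\end{equation}

Let $A$ and $B$ be new large parameters, and let $G(R)$ be the union of the $P\subseteq R$ with $\av w_P>B\av w_R$. Such $P$ have $\av w^\sigma_P=\av\sigma_P^{-1}>B\av w_R/Q$. Lemma \ref{lem:rough}(d), applied to $w\one_R$, then gives
\[
 \sigma(G(R))\le Q^C(B\av w_R)^{-4/3}\int_Rw^{1/3}\le Q^CB^{-4/3}\sigma(R).
\]
Put $G_j=\bigcup_{R\in\mathcal T_j}G(R)$ and define
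\[
 f_j=f\one_{\{2^{j-2}<g\le A2^j\}\setminus G_j},\qquad
 f'=A\sigma\sup_j2^j\one_{G_j},\qquad
 f''=A^{-1/3}\sigma\,M_\sigma(g^{3/2})^{2/3}.
\]
By Lemma \ref{lem:rough}(d) and \eqref{Tj} we have $\|f''\|_w\le Q^CA^{-1/3}$ and $\|f'\|_w\le Q^CAB^{-2/3}$. Choose first $A$ and then $B$ as powers of $Q$ so large that $\|Mf'\|_w\le1$ and $\|Mf''\|_w\le1$. Note also that $\sum_j\|f_j\|_w^2\lesssim\log A\lesssim\log Q$. With $T$ a large multiple of $\log Q$, set
\[
 \Gamma=Mf'+Mf''+T^{d/2}\Bigl(\sum_j(Sf_j)^2\Bigr)^{1/2}.
\]
By \eqref{square} we have $\|\Gamma\|_w\lesssim Q\log^CQ$.

We claim that for every $R\in\mathcal S$ the inequality $\av f_R\lesssim\Gamma$ holds on at least half of $E(R)$, measured by $w$. Let $R\in\mathcal T_j$. Then
\[
 f\le2^{j-2}\sigma+f'+f\one_{\{g>A2^j\}}+f_j.
\]
The first term has average at most $\frac14\av f_R$ on $R$, so one of the other three has average at least $\frac14\av f_R$. If it is $f'$ the claim is clear.

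If it is $f\one_{\{g>A2^j\}}$, then $\frac14\av g_R^\sigma\le(A2^j)^{-1/2}\av{g^{3/2}}_R^\sigma$. Therefore $\av g_R^\sigma\lesssim A^{-1/3}M_\sigma(g^{3/2})^{2/3}$ throughout $R$. Multiplying by $\sigma$ and averaging gives $\av f_R\lesssim\av{f''}_R$, and the claim holds again.

If it is $f_j$, we apply Lemma \ref{lem:descent}(ii) to this function, which vanishes on $G(R)$. By \eqref{portion} and the choice of $T$,
\[
 \int_R\beta w\le CBe^{-T/8}w(R)\le\tfrac14w(E(R)).
\]
So $\beta\le\frac12$ on at least half of $E(R)$, and there $\av{f_j}_R^2\le2T^d(Sf_j)^2$. This proves the claim.

For fixed $k$ the sets $E(R)$ with $R\in\mathcal S_k$ are disjoint, and $\av f_R\sim2^k$. Thus \eqref{selected} gives
\[
 \|Mf\|_w^2\lesssim1+\sum_k4^kw(\{\Gamma\ge c2^k\})\lesssim1+\|\Gamma\|_w^2\lesssim Q^2\log^CQ.\qedhere
\]
\end{proof}

The other values of $p$ follow by Rubio de Francia extrapolation, in the form given in \cite{Duo}. That argument involves the norm of $M$ itself, but with a power small enough to be absorbed.

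\begin{proof}[Proof of Theorem \ref{thmA} for $1<p<2$]
Let $\Lambda=\|M\|_{L^p(w)}$. Given a non-zero $f\ge0$, put $\nu=\sum_{n\ge0}(2\Lambda)^{-n}M^nf$. Then $f\le\nu$, $M\nu\le2\Lambda\nu$ and $\|\nu\|_{L^p(w)}\le2\|f\|_{L^p(w)}$. The weight $v=w\nu^{p-2}$ satisfies
\[
 \av v_R\le(2\Lambda)^{2-p}\av\nu_R^{p-2}\av w_R,\qquad
 \av{v^{-1}}_R\le\av\nu_R^{2-p}\av{w^{-1/(p-1)}}_R^{p-1},
\]
so $[v]_{A_2}\le(2\Lambda)^{2-p}[w]_{A_p}$. Moreover $\int f^2v\le\int f^pw$, and by H\"older's inequality
\[
 \int(Mf)^pw\le\Bigl(\int(Mf)^2v\Bigr)^{p/2}\Bigl(\int\nu^pw\Bigr)^{1-p/2}.
\]
Lemma \ref{lem:rough}(a) shows that $\log\Lambda\lesssim\log(e[w]_{A_p})$. So the case $p=2$ gives
\[
 \Lambda\lesssim\Lambda^{2-p}[w]_{A_p}\log^C(e[w]_{A_p}),
\]
and the theorem follows after dividing by $\Lambda^{2-p}$.
\end{proof}

\begin{remark}\label{rem:largep}
For $p>2$ the same method gives $\|M\|_{L^p(w)}\lesssim[w]_{A_p}\log^C(e[w]_{A_p})$. By Theorem \ref{thmA}, the norm $\Lambda$ of $M$ on $L^{p'}(w^{1-p'})$ obeys this bound. Build $\nu$ as above in that space, starting from $(Mf)^{p-1}w$, and put $v=w^{1-\theta}\nu^\theta$ with $\theta=\frac{p-2}{p-1}$. Then $[v]_{A_2}\le[w]_{A_p}^{1-\theta}(2\Lambda)^\theta$, and
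\[
 \int(Mf)^pw\le\int(Mf)^2v,\qquad \int f^2v\lesssim\|f\|_{L^p(w)}^2\|Mf\|_{L^p(w)}^{p-2}.
\]
The bound now follows from the case $p=2$. Our argument does not reach the exponent $1/(p-1)$ in this range.
\end{remark}

\end{document}
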